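\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\Ct}{\C^\times}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\nv}{\widehat{\mathrm{vol}}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\git}{/\!\!/}
\newcommand{\mn}{\medskip\noindent}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf Symplectic cones: Hamiltonian reduction\\ and volume minimization}
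\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A conical symplectic singularity usually has many gradings, and minimization of the normalized volume selects a canonical one. We show that the canonical grading descends to Hamiltonian reductions. For tori this settles a problem of Xu and Zhuang, and we prove it for every reductive group, with no assumption on the action. The zero level of the moment map may lie entirely in the singular locus, where the hyperk\"ahler quotient construction does not apply. We therefore reduce the twistor lines in place of the metric: they are polynomial maps, so they have limits in the singular locus, and they determine the canonical grading. We also prove that a grading is canonical if and only if its homogeneous components are self-dual under every Hamiltonian torus that preserves it.
\end{abstract}

\section{Introduction}
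Many symplectic singularities in the sense of Beauville \cite{Beauville}, such as quiver varieties and hypertoric varieties, are constructed by Hamiltonian reduction. They come with a contracting $\Ct$-action for which the symplectic form is homogeneous, so they are cones over possibly singular contact orbifolds. This action is far from unique, because it can be composed with Hamiltonian one-parameter groups.

\medskip
A way to choose among these actions comes from Sasaki--Einstein geometry. Martelli, Sparks and Yau \cite{MSY} found that the Euler field of a Ricci-flat K\"ahler cone minimizes a volume function, and Li \cite{Li} extended this function to all valuations centered at a klt singularity. We call a grading \emph{canonical} if its weight valuation minimizes Li's normalized volume.

Namikawa and Odaka \cite{NO} applied this theory to singularities of smoothable projective symplectic varieties and to a class of hyperk\"ahler quotients. Xu and Zhuang \cite{XZK} then proved that every symplectic singularity is formally a cone with a volume minimizing Euler field. Odaka \cite{Odaka} proved that this cone is K-polystable and quasi-regular, and that its regular locus is a hyperk\"ahler cone.

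\medskip
These theorems provide a canonical grading, but they do not say whether a \emph{given} grading is canonical. In their list of open problems \cite{XZP}, Xu and Zhuang consider Hamiltonian reductions by tori and propose an algebraic counterpart of the descent of hyperk\"ahler cone metrics. The problem is whether the canonical grading of a cone induces the canonical grading of its reduction. We solve it for all reductive groups (see Propositions \ref{redform}, \ref{tori} and Theorem \ref{MAIN}).

\begin{theorem}\label{intro1}
Let $X$ be a conical symplectic singularity whose grading is canonical. Let a reductive group $G$ act on $X$ by graded Poisson automorphisms, with homogeneous moment map $\mu:X\to\g^*$. Let $Y$ be an irreducible component of $\mu^{-1}(0)\git G$ of positive dimension, with its reduced structure.

\mn Then the normalization of $Y$ is a conical symplectic singularity, and the grading it inherits from $X$ is canonical. In particular, with this grading it is K-polystable and its regular locus is a hyperk\"ahler cone. If $G$ is a torus, then the scheme $\mu^{-1}(0)\git G$ is itself integral and normal.
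\end{theorem}

There are two difficulties. First, the hyperk\"ahler quotient \cite{HKLR} and its stratified version \cite{DS} need a smooth metric along the orbits in question. Odaka's metric is defined only on the regular locus of $X$, which $\mu^{-1}(0)$ may miss altogether (Example \ref{ex1}). Second, $Y$ may have symmetries that do not come from $X$, so it is not enough to vary the grading within a torus acting on $X$.

\medskip
We deal with both by means of homogeneous maps $\C^2\to X$, which we call \emph{lines}. The symplectic form assigns an area to each line. We show that a grading is canonical exactly when there is an antiholomorphic automorphism $\sigma$ such that a general point $x$ is joined to $\sigma(x)$ by a line of large area. Lines of this kind can be moved into $\mu^{-1}(0)$ by a limiting argument that never evaluates the metric at a singular point. The same characterization leads to a test involving only the coordinate ring (see Theorem \ref{crit}).

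\begin{theorem}\label{intro2}
The grading $R=\bigoplus_kR_k$ of a conical symplectic singularity is canonical if and only if each $R_k$ is a self-dual representation of every torus of graded Poisson automorphisms.
\end{theorem}

Our lines are the twistor lines of \cite{HKLR,Swann}. They are orbits of a local action of $\Hq^\times$, which was integrated in \cite[Theorem 6.16]{NO} under additional hypotheses; for weights of isolated singularities see also \cite{LL}. Since the metric is incomplete, we have to prove in general that these orbits are algebraic. The use of the area as a function of two points is close to the method behind the classification of contact Fano manifolds \cite{OpenAI,HLW}, which goes back to Wi\'sniewski (see \cite{Fu}). The passage to the zero level is a variant of the Kempf--Ness argument \cite{KN}.

\medskip
Section 2 fixes the conventions and states the known results that we use. In Section 3 we introduce lines and obtain a sufficient condition for a grading to be canonical. Section 4 shows that this condition is necessary. Reductions are treated in Section 5, and the last section lists some questions that remain open.

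\section{Principles of conical symplectic geometry}
We work over $\C$, and varieties are irreducible. A \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\omega$ on $X_\reg$ that extends regularly to a resolution. Such a variety has canonical, hence rational, singularities \cite{Beauville}, and its structure sheaf has a Poisson bracket. The Hamiltonian vector field $V_f$ of a function $f$ is defined by $\iota_{V_f}\omega=-df$.

\subsection{Homogeneous Hamiltonians and pull-backs}
\begin{definition}
A conical symplectic singularity, or briefly a \emph{symplectic cone}, is an affine symplectic variety $X=\Spec R$ of dimension $2n>0$ with a $\Ct$-action such that $R$ has nonnegative weights, $R_0=\C$, and $\omega$ has positive weight. We always rescale the weights so that \emph{$\omega$ has weight $2$}. The weights $k$ in $R=\bigoplus_kR_k$ are then rational numbers.
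\end{definition}

We write $o$ for the vertex and $E$ for the derivation equal to $k$ on $R_k$. For homogeneous generators $f_i$ of weights $k_i>0$ we put $\|x\|=\max_i|f_i(x)|^{1/k_i}$. Another choice of generators changes $\|x\|$ by a bounded factor.

Let $H$ be the linear algebraic group of graded Poisson automorphisms of $X$, and let $\h$ be its Lie algebra. The Liouville form $\vartheta=\frac12\iota_E\omega$ is $H$-invariant and satisfies $d\vartheta=\omega$. Hence every $\eta\in\h$ has a unique Hamiltonian in $R_2$, namely $\iota_\eta\vartheta$. An action $G\to H$ therefore has a distinguished equivariant moment map,
\[
\mu:X\to\g^*,\qquad \mu_\zeta=\iota_{\zeta_X}\vartheta\in R_2 .
\]
This is the holomorphic version of the contact moment map of \cite{GG}.

We use two general facts. By Seidenberg \cite{Seidenberg}, a derivation that preserves an ideal preserves its minimal primes, and every derivation preserves the singular locus. By Kebekus \cite{Kebekus}, reflexive forms can be pulled back along any morphism of varieties with klt singularities, even if the image lies in the singular locus. This pull-back is functorial, commutes with $d$, and extends the pull-back of K\"ahler differentials. In particular, $\phi^*\omega$ is a regular closed form for every morphism $\phi:M\to X$ with $M$ smooth.

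\begin{proposition}\label{tangent}
Let $Z\subset X$ be a closed subvariety preserved by $V_f$, and let $\omega_Z$ be the pull-back of $\omega$ to $Z_\reg$. Then $\iota_{V_f}\omega_Z=-df$ on $Z_\reg$.
\end{proposition}
\begin{proof}
The field $V_f$ lifts to the functorial resolution $p:\tilde X\to X$ \cite{GKK}, and $\iota_{V_f}p^*\omega=-d(f\circ p)$ holds on all of $\tilde X$. The lift is tangent to each component of $p^{-1}(Z)$. Restrict the identity to a component that dominates $Z$. On a dense open subset of it, $p^*\omega$ restricts to $p^*\omega_Z$, and the claim follows.
\end{proof}

\subsection{Canonical gradings}
For a valuation $v$ centered at $o$, let $\nv(v)=A(v)^{2n}\,\mathrm{vol}(v)$, where $A$ is the log discrepancy \cite{Li}. This function has a minimizer \cite{Blum}, which is unique up to scaling \cite{XZU}. By \cite{Liu}, its minimum is
\begin{equation}\label{liu}
\nv(X)=\inf_{\mathfrak a}\ \mathrm{lct}(\mathfrak a)^{2n}\,\mathrm{mult}(\mathfrak a),
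\end{equation}
where $\mathfrak a$ runs over the ideals with zero set $\{o\}$. Let $\wt(f)$ denote the lowest weight occurring in $f$. Then $A(\wt)=2n$, the weight of $\omega^n$.

\begin{definition}
The grading of $X$ is \emph{canonical} if $\nv(\wt)=\nv(X)$.
\end{definition}

\begin{theorem}[\cite{NO,XZK,Odaka}]\label{known}
Let $X$ be a symplectic cone.
\begin{enumerate}
\item The completion of $X$ at $o$ is Poisson isomorphic to the completion of a symplectic cone with canonical grading. Under this isomorphism the minimizer, suitably scaled, becomes the weight valuation.
\item If the grading of $X$ is canonical, then $X$ is K-polystable, and $U=X_\reg\setminus\{o\}$ has a Ricci-flat K\"ahler cone metric $g_0$ with holomorphic Euler field $E$. Its radius is comparable with $\|x\|$, and $\omega$ is parallel.
\end{enumerate}
\end{theorem}
\noindent Part 1 is \cite[Theorem 6.2]{XZK}, together with the quasi-regularity proved in \cite{Odaka}. Part 2 is \cite[Theorems 1.1, 1.2 and Lemma 2.1]{Odaka}.

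\begin{proposition}\label{xi}
For every symplectic cone there is a diagonalizable $\eta\in\h$ with rational eigenvalues such that $E+\eta$ defines a canonical grading. Suppose that $\kappa$ is an antilinear graded Poisson automorphism of $R$ and that $\kappa^2$ is scalar on each $R_k$. Then $\eta$ can be chosen to commute with $\kappa$.
\end{proposition}
\begin{proof}
Let $v$ be the minimizer. Theorem \ref{known} gives a derivation $\xi$ of the completion of $R$ such that
\begin{equation}\label{split}
\xi\{f,f'\}=\{\xi f,f'\}+\{f,\xi f'\}-2\{f,f'\},\qquad v\big(\xi f-v(f)f\big)>v(f)\quad(f\ne0).
\end{equation}
By uniqueness, $v$ is $\Ct$-invariant, so $v(f)$ is the least value of $v$ on the homogeneous components of $f$. Hence the weight zero component of $\xi$ also satisfies \eqref{split}, and we may assume that $\xi$ preserves each $R_k$. The valuation $v\circ\kappa$ has the same log discrepancy and volume as $v$, so it equals $v$. We may therefore replace $\xi$ by $\frac12(\xi+\kappa\xi\kappa^{-1})$, which commutes with $\kappa$.

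By \eqref{split}, $\xi$ preserves the finite filtration of $R_k$ defined by $v$, and it acts on the successive quotients by the corresponding values of $v$. These values are distinct. So $\xi$ is diagonalizable and $v$ is its weight valuation. Put $\eta=\xi-E$.
\end{proof}

\begin{proposition}\label{finite}
Let $X'\to X$ be a finite surjective graded Poisson morphism of symplectic cones. If the grading of $X'$ is canonical, then so is the grading of $X$.
\end{proposition}
\begin{proof}
Let $\delta$ be the degree. The morphism pulls $\omega^n$ back to $\omega'^{\,n}$, so it is crepant, and the vertex has a single preimage. Pulling back an ideal thus preserves its log canonical threshold and multiplies its multiplicity by $\delta$. By \eqref{liu}, $\nv(X')\le\delta\,\nv(X)$. Since $R'$ is a finite graded $R$-module of rank $\delta$, we also have $\nv(\wt')=\delta\,\nv(\wt)$. Hence $\nv(\wt)\le\nv(X)$.
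\end{proof}

\subsection{Hyperk\"ahler cones}
Let $\e=E+\bar E$ be the real Euler field. On a K\"ahler manifold we write $\Box=\tr\ddb$, normalized by $\Box|f|^2=|df|^2$ for holomorphic $f$.

\begin{proposition}\label{metric}
If the grading of $X$ is canonical, then $U$ has a real-analytic hyperk\"ahler structure $(g,I,J,K)$, where $I$ is the given complex structure, such that:
\begin{enumerate}
\item $\omega=g(J\cdot,\cdot)+ig(K\cdot,\cdot)$ and $\nabla\e=\mathrm{id}$;
\item the function $\rho=g(\e,\e)$ is comparable with $\|x\|^2$;
\item if $k$ is sufficiently divisible and $s=(s_a)$ is a basis of $R_k$, then $\rho\,\Box\log|s|^2$ is bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
The metric $g_0$ is real-analytic, because it is Ricci-flat and K\"ahler. Its transverse part is the singular K\"ahler--Einstein metric, with bounded potential, of the log Fano pair formed by $\Pe X=\Proj R$ and its branch divisor. By \cite{CCHSTT}, such a metric dominates a positive multiple of the Fubini--Study form $\ddb\log|s|^2$. This is property 3 for $g_0$.

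Write $\mathrm{Re}\,\omega=g_0(A\cdot,\cdot)$. The endomorphism $A$ is parallel, skew and invertible, and it anticommutes with $I$. Put $B=\sqrt{-A^2}$, $g=g_0(B\cdot,\cdot)$, $J=B^{-1}A$ and $K=IJ$. The metric $g$ has the same Levi-Civita connection as $g_0$, which gives property 1. The eigenvalues of $B$ are constant, so the two metrics are uniformly equivalent. Properties 2 and 3 follow.
\end{proof}

\section{Lines and their areas}
In this section $X$ is a symplectic cone whose weights are integers.

\begin{definition}
A \emph{line} in $X$ is a morphism $\gamma:\C^2\to X$ such that $f\circ\gamma$ is a homogeneous polynomial of degree $k$ in the coordinates $(a,b)$ for every $f\in R_k$. We say that $\gamma$ \emph{joins} $\gamma(1,0)$ to $\gamma(0,1)$. The form $\gamma^*\omega$ has weight $2$, so
\[
\gamma^*\omega=\Theta(\gamma)\,da\wedge db
\]
for a number $\Theta(\gamma)$, the \emph{area} of $\gamma$.
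\end{definition}
\noindent A line is determined by the coefficients of the images of the generators of $R$. Thus the lines form an affine algebraic set $\mathcal L(X)$.

\begin{proposition}\label{area}
The area is continuous on $\mathcal L(X)$. If $x,y\in X_\reg$, then it takes only finitely many values on the lines joining $x$ to $y$.
\end{proposition}
\begin{proof}
Let $M$ be a smooth variety mapping to $\mathcal L(X)$, and let $\Gamma:M\times\C^2\to X$ be the corresponding family. The form $\Gamma^*\omega$ is regular and has weight $2$ in $(a,b)$. Hence
\[
\Gamma^*\omega=\Theta\,da\wedge db+da\wedge\alpha_1+db\wedge\alpha_2+\alpha_3 ,
\]
where $\alpha_1,\alpha_2$ are $1$-forms on $M$ depending linearly on $(a,b)$, and $\alpha_3$ is a $2$-form on $M$ depending quadratically on $(a,b)$. In particular, $\Theta$ is regular on $M$. Applying this to resolutions of the components of $\mathcal L(X)$, which are proper and surjective, we get continuity.

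Suppose now that all lines of the family join $x$ to $y$. Near $M\times\{(1,0)\}$ and $M\times\{(0,1)\}$ the pull-back is the ordinary one, and along these two subsets $d\Gamma$ annihilates $TM$. So $\alpha_1$ and $\alpha_2$ vanish at $(1,0)$ and at $(0,1)$. Being linear, they vanish identically, and $d\Gamma^*\omega=0$ gives $d\Theta=0$. The area is therefore constant on each of the finitely many components of the set of lines joining $x$ to $y$.
\end{proof}

\begin{definition}\label{twistor}
Let $\kappa$ be an antilinear graded Poisson automorphism of $R$ with $\kappa^2=(-1)^k$ on $R_k$. Let $\sigma:X\to X$ be the antiholomorphic map given by $\kappa f=\overline{f\circ\sigma}$. We call $\sigma$ a \emph{twistor structure} if there are a nonempty Zariski open set $X^\circ\subset X_\reg$ and a constant $c>0$ such that every $x\in X^\circ$ is joined to $\sigma(x)$ by a line $\gamma$ with $|\Theta(\gamma)|\ge c\|x\|^2$.
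\end{definition}

\begin{theorem}\label{suff}
Suppose that $X$ has a twistor structure $\sigma$. Then the grading of $X$ is canonical. Moreover, the identity component $H_c$ of the centralizer of $\sigma$ in $H$ is a maximal compact subgroup of the identity component $H^0$.
\end{theorem}
\begin{proof}
Fix $x\in X^\circ$. By Proposition \ref{area}, $|\Theta|$ has a finite maximum $m(x)$ on the lines joining $x$ to $\sigma(x)$. An element $h\in H_c$ maps these lines bijectively onto the lines joining $hx$ to $\sigma(hx)$, and it preserves areas. Thus
\[
c\|hx\|^2\le m(x)\qquad\text{whenever } hx\in X^\circ .
\]
The condition $hx\in X^\circ$ fails only on a proper real-analytic subset of the connected group $H_c$. So the whole orbit $H_cx$ is bounded. Elements of $R_k$ are determined by their values at finitely many points of $X^\circ$, so $H_c$ acts on each $R_k$ by a bounded set of operators. As $H_c$ is closed in $H$, it is compact.

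Conjugation by $\kappa$ is an antilinear involution of $\h$, and its fixed space is the Lie algebra of $H_c$. Hence $\dim_{\mathbb R}H_c=\dim_\C H$. No compact subgroup of a complex linear group has larger dimension, and maximal compact subgroups of $H^0$ are connected. So $H_c$ is one of them.

Finally, take $\eta$ as in Proposition \ref{xi}, commuting with $\kappa$. It lies in the Lie algebra of a compact group, and it is diagonalizable with real eigenvalues. Therefore $\eta=0$.
\end{proof}

\section{Twistor lines of a singular hyperk\"ahler cone}
We now prove the converse. In the first two subsections the grading of $X$ is canonical, and we use the metric of Proposition \ref{metric}. The link $S=\{x\in U\mid\rho(x)=1\}$ is in general an incomplete Riemannian manifold. The letter $C$ stands for various positive constants.

\subsection{An estimate near the singular locus}
Take $k$ sufficiently divisible, a basis $s=(s_a)$ of $R_k$, and elements $f=(f_i)$ of $R_k$ whose common zero set is $X\setminus U$. After scaling $f$, the $\Ct$-invariant function
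\[
\psi=\log\big(|f|^2/|s|^2\big)
\]
satisfies $\psi\le-1$. On $S$, the function $|s|$ is bounded above and away from zero, and the sets $\{\psi\ge-m\}$ are compact.

\begin{proposition}\label{W}
There is a smooth function $W>0$ on $S$ such that
\[
\big|\nabla\log|\psi|\big|\le CW,\qquad \int_S\big(W+|\nabla W|\big)<\infty .
\]
\end{proposition}
\begin{proof}
Put $Q_1=\sum_{a,i}|s_a\,df_i-f_i\,ds_a|^2$ and $Q_2=|s|^2|f|^2$, and define $P=1+Q_1/Q_2$ on $S$. Expanding the squares gives
\begin{equation}\label{P}
P=1+\Box\log|s|^2+\Box\log|f|^2+|\partial\psi|^2,
\end{equation}
where all terms are nonnegative. In particular, $|\nabla\psi|^2\le CP$. We will take $W=\sqrt P/|\psi|$.

\mn\emph{Step 1: $P$ is integrable.} Let $d=2n-1$. We work on a log resolution of $\Pe X$ and of the ideal $(f_i)$. Let $\beta=\ddb\log|s|^2$ be the pull-back of the Fubini--Study form, and write $\beta_u=\beta+\ddb u$. The function $\varphi=k\log\rho-\log|s|^2$ is bounded, and $\beta_\varphi$ is a multiple of the transverse K\"ahler form of $S$. So $\varphi$ extends to a bounded $\beta$-plurisubharmonic function. Up to constant factors, the integrals of the four terms of \eqref{P} are the integrals of
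\[
\beta_\varphi^d,\qquad \beta\wedge\beta_\varphi^{d-1},\qquad \beta_\psi\wedge\beta_\varphi^{d-1},\qquad i\partial\psi\wedge\bar\partial\psi\wedge\beta_\varphi^{d-1}
\]
over a dense Zariski open set. We apply the Bedford--Taylor calculus \cite{BT} to $\varphi$ and to the bounded $\beta$-plurisubharmonic functions $\psi_m=\max(\psi,-m)$. The first three integrals are at most $\int\beta^d$. For the last one put
\[
\mathcal E_l=\int i\partial\psi_m\wedge\bar\partial\psi_m\wedge\beta_\varphi^{\,l}\wedge\beta^{d-1-l},\qquad 0\le l\le d-1 .
\]
Integration by parts gives
\[
|\mathcal E_{l+1}-\mathcal E_l|=\Big|\int\varphi\,(\beta_{\psi_m}-\beta)^2\wedge\beta_\varphi^{\,l}\wedge\beta^{d-2-l}\Big|\le4\sup|\varphi|\int\beta^d .
\]
It remains to bound $\mathcal E_0$ independently of $m$.

Locally $\psi=\sum_\nu c_\nu\log|z_\nu|^2$ plus a smooth function. Since $X\setminus U$ has codimension at least $2$, each divisor $\{z_\nu=0\}$ occurring here has image of dimension at most $d-2$ in $\Pe X$. The form $\beta^{d-1}$ is locally dominated by a sum of positive forms $i^{(d-1)^2}\alpha\wedge\bar\alpha$, where the $\alpha$ are holomorphic $(d-1)$-forms pulled back from projective space. Each $\alpha$ restricts to zero on $\{z_\nu=0\}$, so $z_\nu^{-1}dz_\nu\wedge\alpha$ is holomorphic. Hence $i\partial\psi\wedge\bar\partial\psi\wedge\beta^{d-1}$ is bounded, and so is $\mathcal E_0$.

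\mn\emph{Step 2: the function $w=\log P$ satisfies}
\begin{equation}\label{w}
0\le w\le C|\psi|,\qquad \Delta_Sw\ge-CP .
\end{equation}
Each $f_i$ is a linear combination of the $s_a$, so
\[
Q_1\le C\sum_{a,b}|s_a\,ds_b-s_b\,ds_a|^2=2C|s|^4\,\Box\log|s|^2 .
\]
This is bounded on $S$ by Proposition \ref{metric}, and the first inequality follows.

The metric is Ricci-flat, so Bochner's formula shows that $\log Q_1$ is subharmonic on $U$. So is $\log Q_2$. If $Q$ is homogeneous of degree $l$ under $\e$, then $\Delta\log Q=\Delta_S\log Q+l(4n-2)$ along $S$. Hence $\Delta_S\log Q_\nu\ge-C$ for $\nu=1,2$. By convexity of $\log(e^{t_1}+e^{t_2})$, the same bound holds for $\log(Q_1+Q_2)$. On the other hand, $\Delta_S\log Q_2\le C\,\Box\log Q_2\le CP$ by \eqref{P}. Subtracting, and using $P\ge1$, we get the second inequality.

\mn\emph{Step 3.} Let $\chi$ be a compactly supported Lipschitz function on $S$. Multiplying the second inequality in \eqref{w} by $\chi^2w$ and integrating by parts, we get
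\[
\int_S\chi^2|\nabla w|^2\le C\int_S\chi^2wP+4\int_Sw^2|\nabla\chi|^2 .
\]
For $\chi=\max(|\psi|^{-1}-\varepsilon,0)$, both integrands on the right are at most $CP$. Letting $\varepsilon\to0$, we see that $|\nabla w|/|\psi|$ is square integrable. Now $W\le P$ and
\[
|\nabla W|\le\tfrac12\sqrt P\,\frac{|\nabla w|}{|\psi|}+CP ,
\]
so $W$ and $|\nabla W|$ are integrable.
\end{proof}

\subsection{Twistor lines are algebraic}
\begin{theorem}\label{lines}
If the grading of $X$ is canonical, then its weights are integers, and there are a twistor structure $\sigma$ and lines $\gamma_x$, $x\in U$, with the following properties:
\begin{enumerate}
\item $\gamma_x$ joins $x$ to $\sigma(x)$, and $\Theta(\gamma_x)=\rho(x)$;
\item $\|\gamma_x(q)\|\le C\,|q|\,\|x\|$ for all $q\in\C^2$;
\item for every $h\in R_2$,
\begin{equation}\label{quadratic}
h(\gamma_x(a,b))=h(x)\,a^2-(V_h\rho)(x)\,ab+h(\sigma(x))\,b^2 .
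\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Quaternions act on $TU$ by parallel endomorphisms, with $i$ and $j$ acting as $I$ and $J$. For $u\in\Hq$ we have $\nabla(u\e)=u$, so $[u\e,u'\e]=(u'u-uu')\e$. The fields $u\e$ therefore generate a local real-analytic left action of $\Hq^\times$. For imaginary $u$ they are Killing fields that preserve $\rho$.

Let $\gamma_x(q)=q\cdot x$, defined at first for $q$ near $1$. Then
\begin{equation}\label{ode}
d\gamma_x(uq)=u\,\e(\gamma_x(q)),\qquad \gamma_x^*g=\rho(x)\,|dq|^2 .
\end{equation}
We write $q=a+bj$ with $a,b\in\C$. By \eqref{ode}, $\gamma_x$ is holomorphic in $(a,b)$.

\mn\emph{Step 1: for almost every $x\in S$, the trajectories through $x$ of all fields $u\e$, $u\in\C j$, are complete.} Let $\phi_x(u)$ be the image of $x$ under the time-one flow of $u\e$. Let $T(x)\in(0,\infty]$ be the radius of the largest open disc about $0$ in $\C j$ on which $\phi_x$ is defined; it is lower semicontinuous in $x$. Near $0$ we have $\phi_x(u)=\gamma_x(e^u)$. By analyticity, $\phi_x^*g=|de^u|^2$ on the whole disc, so $\phi_x$ is $1$-Lipschitz.

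Fix $T_0<\infty$, and let $D_x$ be the disc of radius $\min(T(x),T_0)$. For fixed $u$, the map $x\mapsto\phi_x(u)$ is injective and volume preserving on its domain. By Fubini's theorem and Proposition \ref{W},
\[
\int_S\int_{D_x}\big(W+|\nabla W|\big)(\phi_x(u))\,du\,dx\le\pi T_0^2\int_S\big(W+|\nabla W|\big)<\infty .
\]
So for almost every $x$, the function $W\circ\phi_x$ and its gradient are integrable on $D_x$. The $L^1$ trace inequality for half-discs then bounds the integrals of $W\circ\phi_x$ over all diameters of $D_x$ by one constant. Since $|\nabla\log|\psi||\le CW$, the function $\psi\circ\phi_x$ is bounded on $D_x$. Thus $\phi_x(D_x)$ lies in a compact subset of $S$, and all the trajectories extend by a uniform time. This forces $T(x)>T_0$. As $T_0$ is arbitrary, $T(x)=\infty$ almost everywhere.

\mn\emph{Step 2: $\gamma_x$ is a line.} Let $F\in R_l$ and $p_x(z)=F(\gamma_x(1+zj))$, a holomorphic germ at $0$. By homogeneity, $F(\gamma_x(a+bj))=a^l\,p_x(b/a)$. If $x\in S$ and $T(x)=\infty$, then
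\[
p_x(z)=(1+|z|^2)^{l/2}\,F\Big(\phi_x\Big(\frac{\arctan|z|}{|z|}\,zj\Big)\Big).
\]
The right-hand side is real-analytic on $\C$ and holomorphic near $0$, so it is entire. Since $F$ is bounded on $S$, it is a polynomial of degree at most $l$. The Taylor coefficients of $p_x$ are real-analytic in $x$. By density and homogeneity, $p_x$ is such a polynomial for every $x\in U$.

If $F\ne0$, choose $x\in S$ with $T(x)=\infty$ and $F(x)\ne0$. The function $F(\phi_x(tj))$ is real-analytic on $\mathbb R$ and equals $(\cos t)^l\,p_x(\tan t)$ for $|t|<\pi/2$. Its order of vanishing at $\pi/2$ is $l-\deg p_x$, so $l$ is an integer. Hence every germ $\gamma_x$ extends to a line, whose coefficients are real-analytic in $x$.

\mn\emph{Step 3: the map $\sigma$.} Let $U'=\{x\in U\mid\gamma_x(\Hq^\times)\subset U\}$, an open set invariant under dilations. If $T(x)=\infty$, then $\gamma_x(e^u)=\phi_x(u)$ for all $u\in\C j$. Every nonzero quaternion is a complex multiple of some $e^u$, so $x\in U'$. Thus $U'$ is dense.

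For $x\in U'$, the relations \eqref{ode} hold on all of $\Hq^\times$ by analyticity. They give $\gamma_{\gamma_x(q)}(q')=\gamma_x(q'q)$, so $\Hq^\times$ acts on $U'$, and $\rho(\gamma_x(q))=|q|^2\rho(x)$. This proves property 2 on $U'$, and by continuity on $U$.

Put $\sigma(x)=\gamma_x(j)$. On $U'$ this is the flow of the Killing field $J\e$ at time $\pi/2$. The Lie derivatives of $I,J,K$ along $J\e$ are $2K,0,-2I$. So $\sigma$ takes $(I,J,K)$ to $(-I,J,-K)$, which means that it is antiholomorphic and that $\sigma^*\omega=\bar\omega$. For $F\in R_l$, the function $\kappa F=\overline{F\circ\sigma}$ is holomorphic on $U$ and has weight $l$. By normality it extends to $X$, and so it lies in $R_l$. Since $j^2=-1$, we get an antilinear graded Poisson automorphism $\kappa$ with $\kappa^2=(-1)^l$ on $R_l$.

\mn\emph{Step 4: the formulas.} At $q=1$, the derivatives of $\gamma_x$ in the directions $1$ and $j$ are $\e$ and $J\e$. Hence $\Theta(\gamma_x)=\omega(\e,J\e)=\rho(x)$. This proves property 1 and shows that $\sigma$ is a twistor structure.

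In \eqref{quadratic}, only the middle coefficient $dh(J\e)$ needs to be computed. With $V=V_h+\bar V_h$ and $d\rho=2g(\cdot,\e)$, we get
\[
dh(J\e)=-\omega(V,J\e)=-g(V,\e)+ig(IV,\e)=-V_h\rho .\qedhere
\]
\end{proof}

\subsection{Recognition of canonical gradings}
For a diagonalizable $\eta\in\h$ with rational eigenvalues, write $R_{k,m}$ for its eigenspace of eigenvalue $m$ in $R_k$. The \emph{slopes} of $\eta$ are the numbers $m/k$ with $k>0$ and $R_{k,m}\ne0$. The greatest and the least slope are attained on generators.

\begin{theorem}\label{crit}
For a symplectic cone $X$, the following are equivalent:
\begin{description}
\item{(1)} the grading is canonical;
\item{(2)} the weights are integers and $X$ has a twistor structure;
\item{(3)} each $R_k$ is a self-dual representation of every torus in $H$;
\item{(4)} for every $\eta$ as above, the greatest and the least slope have sum zero.
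\end{description}
\end{theorem}
\begin{proof}
$(1\Leftrightarrow2)$ These are Theorems \ref{lines} and \ref{suff}.

\mn $(2\Rightarrow3)$ By Theorem \ref{suff}, after a conjugation the compact form of the torus lies in $H_c$. It then commutes with the antilinear map $\kappa$, which must therefore exchange opposite weight spaces in $R_k$.

\mn $(3\Rightarrow4)$ Apply (3) to the torus generated by $\eta$.

\mn $(4\Rightarrow1)$ Take $\eta$ from Proposition \ref{xi}, and let $\pm t$ be its extreme slopes. Since $E+\eta$ has positive weights, $0\le t<1$. With respect to the grading $E+\eta$, the extreme slopes of $\eta$ are $t/(1+t)$ and $-t/(1-t)$. This grading is canonical, so their sum is zero by the implications already proved. Hence $t=0$ and $\eta=0$.
\end{proof}

\begin{corollary}\label{free}
If the effective $\Ct$-action defining the grading is free on $X\setminus\{o\}$, then the grading is canonical.
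\end{corollary}
\begin{proof}
Take $\eta$ from Proposition \ref{xi}, and let $\pm t$ be its extreme slopes for the grading $E+\eta$. The constants and the eigenspaces of slope $\pm t$ span the coordinate ring of a closed subcone $X_\pm\neq\{o\}$. By (3), the $(E+\eta)$-weights of $X_+$ and of $X_-$ generate the same infinite cyclic group $\Lambda$. Their $E$-weights therefore generate $(1-t)\Lambda$ and $(1+t)\Lambda$. Since the action is free, both groups equal the group generated by all $E$-weights of $R$. So $t=0$.
\end{proof}

\section{Hamiltonian reduction of symplectic cones}
Let a reductive group $G$ act on a symplectic cone $X$ through a homomorphism $G\to H$. Put $N=\mu^{-1}(0)$, with its reduced structure, and let $\pi:N\to X_0=N\git G$ be the quotient. For $f\in R^G$, the field $V_f$ preserves $\mu$, so $X_0$ inherits a Poisson bracket. Its irreducible components are $\Ct$-invariant Poisson subvarieties.

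\subsection{The reduced symplectic form}
In this subsection the grading need not be canonical.

\begin{proposition}\label{descent}
Let $M$ be a smooth variety, and let $\phi_1,\phi_2:M\to N$ satisfy $\pi\circ\phi_1=\pi\circ\phi_2$. Then $\phi_1^*\omega=\phi_2^*\omega$.
\end{proposition}
\begin{proof}
The action map $G\times X\to X$ pulls $\vartheta$ back to $\vartheta+\langle\mu,g^{-1}dg\rangle$. Differentiating and using functoriality, we get
\begin{equation}\label{gauge}
(g\cdot\phi)^*\omega=\phi^*\omega\qquad\text{for all morphisms } g:M\to G,\ \phi:M\to N .
\end{equation}
Suppose that $\lambda$ is a one-parameter subgroup and that $\phi^0=\lim_{t\to0}\lambda(t)\phi$ exists. Then $\lambda(t)\phi$ defines a morphism $\C\times M\to N$. By \eqref{gauge}, it pulls $\omega$ back to $\phi^*\omega$ on $\Ct\times M$, hence everywhere. Restricting to $t=0$ gives $(\phi^0)^*\omega=\phi^*\omega$.

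For each $m\in M$, the orbit closures of $\phi_1(m)$ and $\phi_2(m)$ contain the same closed orbit. By the Hilbert--Mumford criterion \cite{Kempf}, there are one-parameter subgroups $\lambda_1,\lambda_2$ of a fixed maximal torus and elements $g,g_1,g_2\in G$ such that
\[
\lim_{t\to0}\lambda_1(t)g_1\phi_1(m)=g\lim_{t\to0}\lambda_2(t)g_2\phi_2(m).
\]
For fixed $\lambda_1,\lambda_2$, this condition defines a closed subset of $M\times G^3$. There are only countably many pairs $(\lambda_1,\lambda_2)$, so a component of one of these subsets dominates $M$. By the first paragraph, the two forms agree on its smooth locus. Hence they agree on $M$.
\end{proof}

\begin{proposition}\label{redform}
Let $Y\subset X_0$ be an irreducible closed Poisson subvariety. Then its normalization $Y^\nu$ is a symplectic variety, whose form $\omega_Y$ is inverse to the inherited Poisson structure. If $M$ is smooth, $\phi:M\to N$, and $\pi\phi(M)\subset Y_\reg$, then
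\begin{equation}\label{compat}
\phi^*\omega=(\pi\circ\phi)^*\omega_Y .
\end{equation}
\end{proposition}
\begin{proof}
Choose a finite \'etale Galois cover $Y'$ of a smooth dense open subset of $Y$ such that $Y'\to Y$ lifts to $N$. By Proposition \ref{descent}, the pull-back of $\omega$ to $Y'$ is Galois invariant. It thus defines a closed rational form $\omega_Y$ on $Y$.

Let $\tilde Y\to Y$ be a resolution. The map $N\times_{X_0}\tilde Y\to\tilde Y$ is a good quotient, so it sends closed invariant sets to closed sets. Hence one of the components of its source maps \emph{onto} $\tilde Y$. Let $M_0$ be a resolution of this component, with the maps $\phi_0:M_0\to N$ and $p:M_0\to\tilde Y$. Proposition \ref{descent}, applied to a component of $M_0\times_YY'$, gives $p^*\omega_Y=\phi_0^*\omega$. In particular, $p^*\omega_Y$ is regular.

Every prime divisor $D\subset\tilde Y$ is dominated by a prime divisor of $M_0$. At a general point of the latter there are analytic coordinates in which $p=(z_1^e,z_2,\dots,z_m)$ and $D$ is the first coordinate hyperplane. A pole of $\omega_Y$ along $D$ would give a pole of $p^*\omega_Y$. So $\omega_Y$ is regular on $\tilde Y$. To get \eqref{compat}, apply Proposition \ref{descent} to the smooth locus of a component of $M\times_YM_0$ that dominates $M$.

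Let $Z$ be a component of $\pi^{-1}(Y)$ that dominates $Y$. It is preserved by $V_f$ for every $f\in R^G$. Proposition \ref{tangent} and \eqref{compat} give $\iota_{V_f}\omega_Y=-df$ on $Y_\reg$, so $\omega_Y$ is inverse there to the Poisson tensor. The bracket extends to $Y^\nu$ \cite{KaledinN}. On the smooth locus of $Y^\nu$ both tensors are regular, so they are mutually inverse at every point.
\end{proof}

\begin{remark}
For trivial $G$, Proposition \ref{redform} is due to Kaledin \cite{Kaledin}. For quiver varieties and for sufficiently large linear representations, the symplectic nature of the singularities was proved in \cite{BS} and \cite{HSS}.
\end{remark}

\begin{proposition}\label{tori}
If $G$ is a torus, then the ring $(R/\mu R)^G=R^G/\mu R^G$ is a normal domain.
\end{proposition}
\begin{proof}
By Proposition \ref{redform} we can reduce in stages, so let $G=\Ct$. If $\mu=0$, the action is trivial. Otherwise $\mu$ is a nonzero element of the domain $R^G$, which is normal and Cohen--Macaulay \cite{Boutot}. So $R^G/\mu R^G$ is Cohen--Macaulay and equidimensional.

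Each component $Y$ of $X_0$ is a prime divisor in $\Spec R^G$, and it is dominated by a prime divisor $Z\subset N$ of $X$. Suppose that $\mu$ vanishes to order at least $2$ along $Y$. Then it does so along $Z$, and $G$ fixes $Z$ pointwise. This is impossible, because the fixed locus in $X_\reg$ is a symplectic submanifold. Thus $R^G/\mu R^G$ is generically reduced, hence reduced.

The components of $X_0$ and of its singular locus are Poisson subvarieties, so they have even dimension by Proposition \ref{redform}. The singular locus therefore has codimension at least $2$, and $X_0$ is normal by Serre's criterion. Being a cone, it is connected, hence irreducible.
\end{proof}

\subsection{Descent of the canonical grading}
\begin{theorem}\label{MAIN}
Suppose that the grading of $X$ is canonical, and let $Y$ be a component of $X_0$ of positive dimension. Then the inherited grading of the symplectic cone $Y^\nu$ is canonical.
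\end{theorem}
\begin{proof}
The component $Y$ is the image of a component of $N\git G^0$ under a finite graded Poisson morphism. By Proposition \ref{finite}, we may assume that $G$ is connected. We may also replace $G$ by its image in $H^0$.

Take $\sigma$, $\kappa$ and the lines $\gamma_x$ from Theorem \ref{lines}. By Theorem \ref{suff}, after conjugating $G$ in $H^0$ we may assume that a maximal compact subgroup of $G$ lies in $H_c$. Then $\kappa\g\kappa^{-1}=\g$. Hence $\kappa$ preserves $R^G$. By uniqueness of homogeneous Hamiltonians, it also preserves the space of all $\mu_\zeta$. So $\sigma$ preserves $N$ and descends to $X_0$.

\mn\emph{Step 1: for every $x\in N$, there is a line $\gamma$ with image in $N$ that joins a point $y$ to $\sigma(y)$, where}
\begin{equation}\label{goal}
\pi(y)=\pi(x),\qquad \Theta(\gamma)\ge c\|y\|^2 .
\end{equation}
Here $c>0$ is any constant with $\rho\ge c\|\cdot\|^2$ on $U$.

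Choose points $x_m\in U$ converging to $x$, and a constant $C$ with $\rho(x_m)\le C$. Fix a right-invariant Riemannian metric on $G$; it is complete. For $\varepsilon>0$, the function
\[
g\longmapsto\rho(gx_m)+\varepsilon\,\mathrm{dist}(1,g)
\]
is continuous, nonnegative and proper, so it attains its minimum at some $g_m$. Comparing with $g=1$, and using that the distance is $1$-Lipschitz, we get
\[
\rho(g_mx_m)\le C,\qquad \mathrm{dist}(1,g_m)\le C/\varepsilon,\qquad
\big|(V_{\mu_\zeta}\rho)(g_mx_m)\big|\le C'\varepsilon|\zeta|\quad(\zeta\in\g),
\]
where $C'$ depends only on the metric on $G$. By property 2 of Theorem \ref{lines}, the lines $\gamma_{g_mx_m}$ lie in a compact subset of $\mathcal L(X)$ that does not depend on $m$ or $\varepsilon$.

Keep $\varepsilon$ fixed. Along a subsequence, the elements $g_m$ converge in $G$, and these lines converge to a line $\gamma^\varepsilon$. It joins a point $y_\varepsilon\in Gx$ to $\sigma(y_\varepsilon)$, and $\Theta(\gamma^\varepsilon)\ge c\|y_\varepsilon\|^2$ because the area is continuous. Both endpoints lie in $N$. So by \eqref{quadratic}, the polynomial $\mu_\zeta\circ\gamma^\varepsilon$ is a multiple of $ab$, with coefficient of modulus at most $C'\varepsilon|\zeta|$.

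Now let $\gamma$ be the limit of the lines $\gamma^\varepsilon$ along a suitable sequence $\varepsilon\to0$. Then $\mu\circ\gamma=0$, and the point $y=\gamma(1,0)$ lies in $\overline{Gx}$. This proves \eqref{goal}.

\mn\emph{Step 2: $\sigma$ induces a twistor structure on $Y^\nu$.} Let $Y^\circ$ be the set of smooth points of $X_0$ that lie in $Y$. For $z\in Y^\circ$, take $\gamma$ as in Step 1 with $\pi(x)=z$. The image of $\pi\circ\gamma$ is irreducible and contains $z$, so it lies in $Y$. In particular, $\sigma(z)\in Y$. Thus $\sigma$ preserves $Y$ and $Y^\circ$, and it lifts to $Y^\nu$. The weights of $Y^\nu$ are integers, and the lifted $\kappa$ has the algebraic properties required in Definition \ref{twistor}.

The normalization map is finite and is an isomorphism over $Y^\circ$. Since $\C^2$ is normal, $\pi\circ\gamma$ lifts to a line in $Y^\nu$ joining $z$ to $\sigma(z)$. By \eqref{compat}, its area is $\Theta(\gamma)$. The generators of the ring of $Y$ are restrictions of homogeneous elements of $R$, and the ring of $Y^\nu$ is integral over it. Hence $\|z\|\le C''\|y\|$, with $C''$ independent of $z$. By \eqref{goal}, $\sigma$ is a twistor structure on $Y^\nu$, and Theorem \ref{suff} finishes the proof.
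\end{proof}

\noindent Together with Propositions \ref{redform} and \ref{tori} and Theorem \ref{known}, this proves Theorem \ref{intro1}. By Corollary \ref{free}, it applies in particular to every reduction of a symplectic vector space, or of a normalized nilpotent orbit closure, with the standard grading.

\begin{example}\label{ex1}
Let $X$ be the nilpotent cone of $\mathfrak{so}_{m+2}$, $m\ge5$, and let $G=SO_m$. Then $N$ consists of the nilpotent matrices
\[
\begin{pmatrix}A&u\\-u^T&0\end{pmatrix},\qquad A=\begin{pmatrix}0&t\\-t&0\end{pmatrix},\quad u\in\mathrm{Mat}_{2\times m}.
\]
They have rank at most $4$, while regular nilpotent elements have rank at least $6$. So $N$ does not meet $X_\reg$.

The invariants are generated by $t$ and the entries of $B=uu^T$. Nilpotency means that $\tr B=-t^2$ and $\det B=0$. Thus $X_0$ is the surface $xy=t^4$. It has gradings with weights $(4+r,4-r,2)$ for all rational $|r|<4$. The inherited grading is the one with $r=0$, which is indeed the only self-dual one.
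\end{example}

\begin{example}
Reductivity cannot be dropped. Let the additive group act on $\C^{2m}$, $m\ge5$, by $(q,p)\mapsto(q,p+tq)$. The zero level is $\{\sum q_i^2=0\}$. Its ring of invariants is the ring of functions on the cotangent bundle of the punctured quadric cone, which is the coordinate ring of the minimal nilpotent orbit closure of $\mathfrak{so}_{m+2}$ (cf.\ \cite{LSS}). The weight one part of the inherited grading is spanned by $q_1,\dots,q_m$. It is not self-dual for the torus $(q,p)\mapsto(\lambda q,\lambda^{-1}p)$, so this grading is not canonical.
\end{example}

\section{Conclusions and outlook}
The canonical grading of a symplectic cone is defined by a minimization over all valuations. We have shown that it can be recognized from a finite-dimensional family of polynomial maps, and that this family passes to Hamiltonian reductions by arbitrary reductive groups. As a result, the normalized volume of a normalized component of the reduction can be read off from the leading term of its inherited Hilbert series.

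Two questions are not answered here. The first is whether Theorem \ref{MAIN} holds for all irreducible Poisson subvarieties of $X_0$, and not only for its components. Our proof would give this if the limiting lines were known to stay in the closure of the symplectic leaf where they start. The second is whether the hyperk\"ahler potential of $Y^\nu$ can always be obtained by minimizing an extension of $\rho$ along the fibres of $\pi$. Both seem to require finer information about the metric along the singular strata.

\end{document}
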